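\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\tr}{tr}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Hy}{\mathbf H}
\newcommand{\Sph}{\mathbf S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\bs}{\backslash}

\begin{document}
\title[Volume growth for orbifolds with a vertex]{Super-exponential growth of volume for hyperbolic orbifolds with a vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Hy^n$ denote the hyperbolic space of dimension $n$, and let $\Gamma$ be a lattice in $\Isom(\Hy^n)$. When $\Gamma$ is arithmetic, its covolume can be evaluated with Prasad's formula, and the smallest values have been studied in detail \cite{Bel04,BE}. In dimension five, Emery and Kellerhals \cite{EK} found the first three values in the cocompact case and realized them by Coxeter groups. In high dimensions the main feature is growth: the logarithm of the smallest arithmetic covolume has order $n^2\log n$. The same growth is conjectured for all lattices. The known estimates point in the opposite direction (see \cite[\S 5]{Bel14}). The general bound of Adeboye and Wei \cite{AW} implies only
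\begin{align}
	\vol(\Gamma\bs\Hy^n) &\ge \exp(-Cn^2\log n) \qquad (n\ge 2), \label{eq:AW}
\end{align}
with an absolute constant $C$.

In this article we prove super-exponential growth, without assuming arithmeticity, for lattices that have a large finite subgroup generated by reflections, as the Coxeter groups of \cite{EK} do. More general generators are allowed. We call \emph{rank} of an isometry $g$ the rank of the endomorphism $g-1$ of $\R^{n,1}$. If $g$ is elliptic, this is the codimension of its fixed set. Thus reflections have rank $1$ and rotations have rank $2$.

\begin{theorem}
	\label{thm:vol}
	For every $k$ there are $c>0$ and $n_0$ with the following property. Let $n\ge n_0$, and let $\Gamma\subset\Isom(\Hy^n)$ be a lattice. Suppose that $\Gamma$ contains a finite subgroup that is generated by elements of rank at most $k$ and whose fixed set has dimension at most $n/\log n$. Then
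	\begin{align*}
		\vol(\Gamma\bs\Hy^n) &\ge e^{cn^2}.
	\end{align*}
\end{theorem}

The hypothesis holds with $k=2$ if the orbifold has a vertex, that is, a point which is the whole fixed set of a group generated by reflections and rotations. It also holds, for large $n$, whenever $\Gamma$ has a subgroup abstractly isomorphic to the alternating group $A_n$ or to $(\Z/2)^{n-1}$. The integral unit group of $-x_0^2+x_1^2+\dots+x_n^2$ is an example, with covolume $\exp(O(n^2\log n))$ by \cite{RT}. So the exponent in Theorem~\ref{thm:vol} is optimal up to a factor $\log n$. Nonarithmetic examples exist in every large dimension, since the hybrids of \cite{GPS} can be built equivariantly under signed permutations of $n-1$ coordinates.

A second motivation comes from the absence of compact Coxeter polytopes in high dimensions. This is Vinberg's theorem \cite{Vin}; for finite volume see Prokhorov \cite{Pro} and the recent bound of Guo and Zheng \cite{GZ}. The double of a compact Coxeter polytope is a hyperbolic orbifold homeomorphic to the sphere $\Sph^n$. One may therefore ask whether the sphere is a quotient of $\Hy^n$ by any discrete group at all. We write $\chi(\Gamma)$ for the orbifold Euler characteristic, and $\chi_{\rm top}(\Gamma)$ for the Euler characteristic of the topological space $\Gamma\bs\Hy^n$.

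\begin{theorem}
	\label{thm:top}
	For every $k$ there are $c>0$ and $n_0$ with the following property. Let $n\ge n_0$ be even, and let $\Gamma\subset\Isom(\Hy^n)$ be a cocompact lattice containing a nontrivial orientation-preserving element of finite order. If every point stabilizer in $\Gamma$ is generated by elements of rank at most $k$, then
	\begin{align*}
		|\chi(\Gamma)| \ge e^{cn} \qquad\text{and}\qquad |\chi_{\rm top}(\Gamma)-\chi(\Gamma)| &\le e^{-cn}\,|\chi(\Gamma)|.
	\end{align*}
	In particular, for all large even $n$, no quotient of $\Hy^n$ by a discrete group of isometries is homeomorphic to $\Sph^n$.
\end{theorem}

The condition on stabilizers holds with $k=4$ whenever the quotient is a topological manifold. For large even $n$, Theorem~\ref{thm:top} contains Vinberg's theorem, though without an explicit dimension bound. It also shows that no closed hyperbolic manifold of large even dimension is a regular branched cover of the sphere by a group of isometries. A related statement for arithmetic manifolds is Emery's theorem \cite{Eme} that compact ones with $|\chi|=2$ do not exist in dimension $n>4$.

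Both theorems come from one inequality, Proposition~\ref{prop:main}. It says that the singular strata of codimension $j$ cut out by elements of bounded rank have total volume at most $e^{-cjn}\vol(\Gamma\bs\Hy^n)$. To prove it we descend to a stratum in steps of bounded codimension. At each step a tube of fixed radius is exponentially larger than its core, while discreteness allows only polynomially many tubes to overlap.

Several ingredients have antecedents. Collars of totally geodesic hypersurfaces were used for volume bounds by Miyamoto \cite{Miy}. Our bound on overlaps is the polynomial method for sets with few distances \cite{DGS}. To leave the thin part we use expansion on average, in the spirit of Kazhdan and Margulis and of \cite{EM,GLM}. The metric geometry near the mirrors of a Coxeter polytope has been exploited, in fixed dimension, by Fisher and Hurtado \cite{FH} and by Raimbault \cite{Rai}. Samet \cite{Sam} bounded the number of singular strata linearly in the volume, again in fixed dimension. What our results do not cover is stated in \S\ref{sec:rmks}.

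\section{Definition and properties of the flats}
\label{sec:flats}

We fix $k\ge2$, which is no loss of generality, and put $K=2k$. The letters $c$ and $C$ denote positive constants that depend only on $k$ and may change from line to line. The integer $n$ is large in terms of $k$. Since we will pass to subspaces, we work with a lattice $\Lambda\subset\Isom(\Hy^m)$ for any $2\le m\le n$. We view $\Hy^m$ as a hyperboloid in $\R^{m,1}$.

A \emph{subspace} is a nonempty complete totally geodesic submanifold $X\subset\Hy^m$. We write $\Lambda_X$ for its pointwise stabilizer, and $\Lambda^X$ for the group of isometries of $X$ induced by its setwise stabilizer. A \emph{flat} is the fixed set of a finite subgroup of $\Lambda$. It is a \emph{$k$-flat} if the subgroup can be generated by elements of rank at most $k$.

The flats form a locally finite family, so for a flat $X$ the map $\Lambda^X\bs X\to\Lambda\bs\Hy^m$ is proper. A flat that enters deep into a cusp passes through the cusp point and has compact cross-section there. Hence $\Lambda^X$ is a lattice in $\Isom(X)$ when $\dim X\ge2$. We put
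\begin{align*}
	v(X)=\vol(\Lambda^X\bs X)\quad\text{if }\dim X\ge2,\qquad v(X)&=1\quad\text{if }\dim X\le1 .
\end{align*}
A flat $Y$ of $\Lambda^X$ is also a flat of $\Lambda$. Replacing $\Lambda^X$ by $\Lambda$ can only decrease $v(Y)$ and merge equivalence classes. We use this without comment when we bound sums of $v(Y)$ from above.

For $Z\in\so(m,1)$ and $x\in\Hy^m$ we put
\begin{align*}
	\tau(Z)=-\tfrac12\tr Z^2,\qquad Q_Z(x)=\langle Zx,Zx\rangle,\qquad \|Z\|_x^2&=\tau(Z)+2Q_Z(x).
\end{align*}
In an orthonormal basis beginning with $x$, the number $\|Z\|_x^2$ is half the sum of the squares of the entries of $Z$. So $\|\cdot\|_x$ is a Euclidean norm, and
\begin{align}
	\|Z\|_{x'} &\le e^{d(x,x')}\|Z\|_x. \label{eq:lip}
\end{align}
If $Z$ vanishes on a subspace, its norm is constant there, and we denote it by $\|Z\|$.

Let $\cZ(\Lambda)$ be the set of nonzero $Z\in\so(m,1)$ of rank at most $K$ with $\exp Z\in\Lambda$. A point $x$ is \emph{$\eta$-thick} if $\|Z\|_x>\eta$ for all $Z\in\cZ(\Lambda)$. These notions, and the next two propositions, apply to any discrete group $\Lambda$.

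\begin{prop}
	\label{prop:zass}
	There is $\delta\in(0,1/100)$, depending only on $k$, such that for every $x$ the elements $Z\in\cZ(\Lambda)$ with $\|Z\|_x\le3\delta$ commute with each other.
\end{prop}
\begin{proof}
	Take two such elements. Together with $x$, their images span a Lorentzian subspace of dimension at most $2K+1$. Both preserve it and vanish on its orthogonal complement. We are thus reduced to a discrete subgroup of $\SO(2K,1)$. For small $\delta$, the Zassenhaus theorem \cite[Theorem 8.16]{Rag} places the two exponentials in a connected nilpotent subgroup. Such subgroups of $\SO(2K,1)$ are abelian, and we conclude by taking logarithms.
\end{proof}

We fix this $\delta$. By discreteness, only finitely many $Z\in\cZ(\Lambda)$ satisfy $\|Z\|_x\le3\delta$. An element of $\so(m,1)$ is elliptic or loxodromic if it is semisimple, and parabolic otherwise. Commuting parabolic elements fix the same ideal point. Commuting loxodromic elements have the same axis. Finitely many commuting elliptic elements have a common zero in $\Hy^m$.

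A commuting set of semisimple elements of $\cZ(\Lambda)$ has a common complex eigenbasis. Each member is nonzero on at most $K$ basis vectors, which form its \emph{support}. There are at most $(n+2)^K$ possible supports, and the support determines the kernel.

\begin{prop}
	\label{prop:count}
	There are $\varepsilon\in(0,1/4]$ and $L\in\Z_{>0}$, depending only on $k$, with the following property. Let $S$ be the set of $g\in\Lambda$ of rank at most $k$ with $d(x,gx)\le4\varepsilon$.
	\begin{enumerate}
		\item If $x$ is $\delta/2$-thick, then $|S|\le n^C$, and the elements of $S$ have order at most $L$.
		\item If $x$ is $n^{-7}$-thick, then $|S|\le\exp(Cn\log n)$.
	\end{enumerate}
\end{prop}
\begin{proof}
	(1) Let $g,g'\in S$. All elements of $G=\langle g,g'\rangle$ have rank at most $K$, and as above $G$ embeds in $\Isom(\Hy^K)$ with $x$ as base point. By thickness, $G$ meets a fixed neighbourhood of the identity trivially. By compactness, the number of elements of $G$ that move $x$ by at most $1$ is then bounded by some $L=L(k)$.

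	Put $\varepsilon=1/(4L)$. Words of length at most $L$ in $g^{\pm1},g'^{\pm1}$ move $x$ by at most $1$. So the balls of the word metric cannot increase strictly up to radius $L$, and $|G|\le L$. It follows that
	\begin{align*}
		\sigma(g,g') &= m+1-\tr(g^{-1}g')
	\end{align*}
	is a sum of at most $K$ numbers $1-\zeta$, where $\zeta$ is a root of unity of order at most $L$. It lies in a finite set $T$ depending only on $k$, and it vanishes only for $g=g'$.

	The $S\times S$ matrix with entries $\prod_{t\in T\setminus\{0\}}(1-\sigma(g,g')/t)$ is therefore the identity. It is also an entrywise product of at most $|T|$ matrices, each of rank at most $(n+1)^2+1$. Hence $|S|\le((n+1)^2+1)^{|T|}$.

	(2) Use an orthonormal basis beginning with $x$. For $g\in S$ we can write $g-1=UW^{\mathsf T}$, where $U,W$ are $(m+1)\times k$ matrices of bounded Euclidean norm. The possible pairs $(U,W)$ are covered by $(Cn^7)^{2k(n+1)}$ sets of diameter $cn^{-7}$. If $g\ne g'$ came from the same set, $\log(g^{-1}g')$ would be an element of $\cZ(\Lambda)$ of norm less than $n^{-7}$ at $x$.
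\end{proof}

We call a subspace $Y$ \emph{tame} for $\Lambda$ if every $Z\in\cZ(\Lambda)$ vanishing on $Y$ has $\|Z\|>\delta$. A subspace containing a tame one is tame. The next result shows that Proposition~\ref{prop:count} applies on a large part of any tame flat.

\begin{prop}
	\label{prop:thick}
	Let $Y$ be a tame flat of dimension $d\ge2$.
	\begin{enumerate}
		\item The $n^{-7}$-thick points make up at least a third of the volume of $\Lambda^Y\bs Y$.
		\item If $d\ge\sqrt n$, the same holds for the $\delta/2$-thick points.
	\end{enumerate}
\end{prop}
\begin{proof}
	Let $\cZ'$ be the set of $Z\in\cZ(\Lambda)$ with $\tau(Z)\le\delta^2$. By tameness, none of these vanishes on $Y$. Fix $Z\in\cZ'$, and regard $Q=Q_Z$ as a quadratic form. For $y\in Y$ and an orthonormal basis $e_1,\dots,e_d$ of $T_yY$, the number
	\begin{align*}
		t &= \sum_i Q(e_i)-Q(y)
	\end{align*}
	is the trace of $Q$ on the linear span of $Y$, so it does not depend on $y$.

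	Write $Ze_i=f_i+\langle Zy,e_i\rangle y$ with $f_i\perp y$. Put $a=\sum\langle f_i,f_i\rangle$ and $b=\sum\langle Zy,e_i\rangle^2$. Then $0\le b\le Q(y)$ and $t=a-b-Q(y)$. Differentiating along geodesics of $Y$ gives
	\begin{align*}
		\Delta Q=2t+2(d+1)Q,\qquad |\nabla Q|^2&\le4Qa .
	\end{align*}
	Define $q=q_Z=Q+\max(t,0)$ on $Y$. This function is positive, since $q(y)=0$ would force $Zy=0$ and $a=0$. From $-2Q\le t\le a\le t+2Q$ we obtain
	\begin{align}
		Q\le q\le2\|Z\|_y^2,\qquad |\nabla q|^2&\le8Qq, \label{eq:q1}\\
		2q+2(d-2)Q\le\Delta q&\le2(d+1)q. \label{eq:q2}
	\end{align}

	(1) Define an invariant function on $Y$ by
	\begin{align*}
		\varphi(y) &= \min\bigl(\{\delta^2\}\cup\{q_Z(y): Z\in\cZ'\}\bigr).
	\end{align*}
	The minimum is attained, because $q_Z(y)\le\delta^2$ implies $\|Z\|_y^2\le3\delta^2$. Let $\rho=4\log n$ and $\eta=\delta^2e^{-3\rho}$. Let $y'$ be a uniform random point on the sphere of radius $\rho$ about $y$ in $Y$. We claim that if $\varphi(y)\le\eta$, then $\varphi(y')>\varphi(y)$ with probability at least $3/4$.

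	By \eqref{eq:q1} we have $|\nabla\log q_Z|\le3$. So $q_Z(y)>\delta^2$ implies $q_Z(y')>\eta$. The remaining elements of $\cZ'$ form a commuting set $\cA$. It suffices to show that, with probability at least $3/4$, we have $Q_Z(y')>Q_Z(y)$ for all $Z\in\cA$.

	The elements of $\cA$ have a simultaneous normal form, of one of three kinds.
	\begin{itemize}
		\item They are rotations in fixed orthogonal planes.
		\item They are sums of such rotations and a translation along a fixed geodesic.
		\item In the half-space model with coordinates $(u,h)$, they are sums of Euclidean rotations in fixed planes and a translation orthogonal to these planes.
	\end{itemize}
	In the last case, $1/h$ and the $u_i/h$ are linear forms on $\R^{m,1}$. So in each case there are linear forms $\ell_0,\dots,\ell_m$ such that every $Q_Z$, $Z\in\cA$, is a nonnegative combination of the squares $\ell_i^2$ and, in the second case, of the product $\ell_0\ell_1$. In that case $\ell_0$ and $\ell_1$ are positive on $\Hy^m$. No $Q_Z$ vanishes identically on $Y$. It is thus enough to have $|\ell_i(y')|>|\ell_i(y)|$ for each $\ell_i$ that is not identically zero on $Y$.

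	For such a form $\ell$ we have
	\begin{align*}
		\ell(y') &= \ell(y)\cosh\rho+|\nabla\ell(y)|\,\xi\sinh\rho,
	\end{align*}
	where $\xi$ is a coordinate of a uniform unit vector in $\R^d$. The inequality $|\ell(y')|\le|\ell(y)|$ is impossible unless $|\nabla\ell(y)|\sinh\rho\ge|\ell(y)|(\cosh\rho-1)$. It therefore confines $\xi$ to an interval $I$ of length at most $2/(\cosh\rho-1)$. Since $d\ge2$, this has probability at most $C\sqrt{n|I|}\le Cn^{-3/2}$. Summing over the forms proves the claim.

	Now choose $y$ uniformly in $\Lambda^Y\bs Y$. The geodesic flow and the flip preserve the Liouville measure, so the law of $(\varphi(y),\varphi(y'))$ is symmetric. Hence $\varphi(y')>\varphi(y)$ has probability at most $1/2$. By the claim, $\varphi(y)\le\eta$ has probability at most $2/3$. If $\varphi(y)>\eta$, then \eqref{eq:q1} shows that every $Z\in\cZ(\Lambda)$ has $\|Z\|_y^2>\eta/2>n^{-14}$.

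	(2) We write $\E$ for the average over $\Lambda^Y\bs Y$. Let $\nu_r(y)$ be the number of semisimple $Z\in\cZ(\Lambda)$ with $\|Z\|_y\le r$. The function $\nu_{3\delta}$ has compact support in $\Lambda^Y\bs Y$. Indeed, deep in a cusp such a $Z$ would commute with a full lattice of translations, by Proposition~\ref{prop:zass}, and would itself be a translation.

	Put $s=(d-6)/4$. From \eqref{eq:q1} and \eqref{eq:q2},
	\begin{align*}
		\Delta q^{-s} &= -sq^{-s-1}\bigl(\Delta q-(s+1)|\nabla q|^2/q\bigr)\le-2sq^{-s}.
	\end{align*}
	Let $q_0=2\delta^2$. Define $F(q)=q^{-s}-q_0^{-s}+sq_0^{-s-1}(q-q_0)$ for $q\le q_0$, and $F(q)=0$ otherwise. For $Z\in\cZ'$, the condition $q_Z(y)\le q_0$ implies $\|Z\|_y\le3\delta$. So the sum of $F(q_Z)$ over the semisimple $Z\in\cZ'$ is a compactly supported $C^{1,1}$ function on $\Lambda^Y\bs Y$. Its Laplacian has average zero. With \eqref{eq:q2} this gives
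	\begin{align*}
		\E\sum_{q_Z\le q_0}(q_0/q_Z)^s &\le (d+1)\,\E\,\nu_{3\delta},
	\end{align*}
	the sum being over semisimple $Z\in\cZ'$. If $\|Z\|_y\le\delta/2$, then $Z\in\cZ'$ and $q_Z(y)\le q_0/4$. Therefore
	\begin{align}
		4^s\,\E\,\nu_{\delta/2} &\le (d+1)\,\E\,\nu_{3\delta}. \label{eq:decay}
	\end{align}

	On the other hand, the elements counted by $\nu_{3\delta}(y)$ commute. Those with a given support span a real vector space of dimension at most $2K$, consisting of semisimple elements of rank at most $K$. Its ball of radius $3\delta$ is covered by $C$ sets of diameter $\delta/2$. Taking differences, we see that each set contains at most $1+\nu_{\delta/2}(y)$ of our elements. Thus
	\begin{align*}
		\nu_{3\delta} &\le C(n+2)^K(1+\nu_{\delta/2}).
	\end{align*}
	Since $d\ge\sqrt n$, this and \eqref{eq:decay} give $\E\,\nu_{\delta/2}\le1/9$.

	It remains to treat parabolic elements. For an ideal point $\omega$, let $R_\omega(r)$ be the set of $y\in Y$ at which some parabolic $Z\in\cZ(\Lambda)$ fixing $\omega$ has norm at most $r$. The sets $R_\omega(3\delta)$ are pairwise disjoint.

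	Suppose that $R_\omega(\delta)$ contains a point $y$. The conjugates of the corresponding $Z$ under $\Lambda_Y$ have the same norm at $y$, so they commute with $Z$. Hence $\Lambda_Y$ fixes $\omega$. As $Y=\Fix(\Lambda_Y)$, the point $\omega$ lies on the boundary of $Y$. Flowing away from $\omega$ for unit time preserves $Y$ and multiplies its volume by $e^{d-1}$. By \eqref{eq:lip} it maps $R_\omega(\delta)$ into $R_\omega(3\delta)$. These maps are equivariant, so the union of the $R_\omega(\delta)$ has relative volume at most $e^{1-d}$. Since $1/9+e^{1-d}<2/3$, the proof is complete.
\end{proof}

We now describe the two kinds of steps by which we descend. A flat $Y$ is \emph{narrow} if it is the zero set of some $Z\in\cZ(\Lambda)$ such that $\|Z\|\le\delta$ and no element of $\cZ(\Lambda)$ vanishing on $Y$ has smaller norm. Its codimension lies between $2$ and $K$. A subspace that is not tame is contained in a narrow flat: take the zero set of an element of least norm vanishing on it.

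\begin{prop}
	\label{prop:narrow}
	Summing over the classes of narrow flats of dimension $d$, we have
	\begin{align*}
		\sum v(Y) &\le n^Ce^{-cd}\,v(\Hy^m).
	\end{align*}
\end{prop}
\begin{proof}
	If $d\le1$, then $m\le K+1$. We use the theorem of Samet \cite{Sam}: for fixed $m$, the number of conjugacy classes of isotropy subgroups in a lattice of $\SO(m,1)^\circ$ is at most a constant times its covolume. Narrow flats are fixed sets of orientation-preserving elements, so this settles the case.

	Let $d\ge2$ and $j=m-d$. For a narrow flat $Y$, let $Z$ be as in the definition, and put $\theta=\|Z\|$. The finite group $\Lambda_Y\subset\Or(j)$ contains no element $\exp Z'$ with $0<\|Z'\|<\theta$. By Jordan's theorem, it has a subgroup of index at most $C$ inside a torus of dimension $j/2$. Hence $|\Lambda_Y|\le C\theta^{-j/2}$.

	Consider the tube of radius $r=\log(3\delta/\theta)\ge\log3$ about $Y$. Modulo the stabilizer of $Y$ it has volume
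	\begin{align*}
		\frac{v(Y)\vol(\Sph^{j-1})}{|\Lambda_Y|}\int_0^r\sinh^{j-1}(u)\cosh^d(u)\,du &\ge c\,(3/2)^d\,v(Y).
	\end{align*}
	For the inequality, integrate over $[r-\frac1{10},r]$ and use $j-1\ge j/2$. By \eqref{eq:lip}, we have $\|Z\|_x\le3\delta$ on the tube. So the elements $Z$ belonging to the tubes through a given point commute, and there are at most $(n+2)^K$ such tubes. Integrating this bound over $\Lambda\bs\Hy^m$ gives the result.
\end{proof}

Let $X$ be a flat. We say that a flat $Y\subsetneq X$ of dimension at least $2$ is \emph{ordinary in $X$} if it satisfies two conditions:
\begin{itemize}
	\item $Y=X\cap\Fix(g)$ for some $g\in\Lambda$ of rank at most $k$;
	\item $Y$ is tame both for $\Lambda$ and for $\Lambda^X$.
\end{itemize}
The element $g$ need not preserve $X$.

\begin{prop}
	\label{prop:ordinary}
	Summing over the $\Lambda^X$-classes of ordinary flats of dimension $d$ in $X$, we have $\sum v(Y)\le\exp(Cn\log n)\,v(X)$. If $d\ge\sqrt n$, then
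	\begin{align*}
		\sum v(Y) &\le n^Ce^{-cd}\,v(X).
	\end{align*}
\end{prop}
\begin{proof}
	Put $\eta=\delta/2$ if $d\ge\sqrt n$, and $\eta=n^{-7}$ otherwise. Let $Y^*$ be the set of points of $Y$ that are $\eta$-thick for $\Lambda$. Let $T_Y$ be the set of points of $X$ within distance $\varepsilon$ of $Y$ whose projection to $Y$ lies in $Y^*$.

	The codimension $j$ of $Y$ in $X$ is at most $k$. Since $Y$ is tame for $\Lambda^X$, the group $(\Lambda^X)_Y\subset\Or(j)$ has order at most $C$. By Proposition~\ref{prop:thick}, the volume of $T_Y$ modulo its stabilizer in $\Lambda^X$ is at least
	\begin{align*}
		c\,v(Y)\int_0^\varepsilon\sinh^{j-1}(u)\cosh^d(u)\,du &\ge c\cosh^d(\varepsilon/2)\,v(Y).
	\end{align*}

	Let $x\in T_Y$, and let $y\in Y^*$ be its projection. If $x$ also lies in $T_{Y'}$, where $Y'=X\cap\Fix(g')$, then $g'$ moves $y$ by at most $4\varepsilon$. Proposition~\ref{prop:count}, applied at $y$, bounds the number of such $Y'$. The bound is $n^C$ if $d\ge\sqrt n$, and $\exp(Cn\log n)$ otherwise. We conclude by integrating over $\Lambda^X\bs X$.
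\end{proof}

\section{Proof of Theorem \ref{thm:vol}}
\label{sec:proof-1}

We first introduce weights that absorb the estimates of \S\ref{sec:flats}. Let $c_1$ be a value of $c$ valid in Propositions~\ref{prop:narrow} and~\ref{prop:ordinary}. Put $\beta=c_1/(2K)$ and $D=\lceil\sqrt n\,\rceil$. Define $w(n)=1$ and
\begin{align*}
	w(i-1) &= \begin{cases} e^{-\beta i}\,w(i) & \text{if } D<i\le n,\\ \exp(n^{5/4})\,w(i) & \text{if } 1\le i\le D.\end{cases}
\end{align*}
Since $Dn^{5/4}=o(n^2)$, we have
\begin{align}
	w(d) &\le e^{-cn(n-d)}\qquad(0\le d\le n). \label{eq:w}
\end{align}
The \emph{mass} of a flat is $\mu(Y)=v(Y)/w(\dim Y)$. The mass of an invariant family of flats is the sum of $\mu$ over its classes. Theorem~\ref{thm:vol} will follow quickly from the next statement.

\begin{prop}
	\label{prop:main}
	The $k$-flats $Y\ne\Hy^m$ of dimension at least $2$ have total mass at most $\mu(\Hy^m)$. In particular, for a lattice $\Gamma\subset\Isom(\Hy^n)$, summing over the classes of these flats gives
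	\begin{align}
		\sum e^{cn(n-\dim Y)}\,v(Y) &\le \vol(\Gamma\bs\Hy^n). \label{eq:main}
	\end{align}
\end{prop}
\begin{proof}
	Let $X$ be a flat of dimension at least $2$. A \emph{narrow step} leads from $X$ to a narrow flat of $\Lambda^X$. An \emph{ordinary step} leads from $X$ to a flat that is ordinary in $X$. Either step arrives in a dimension $d$ with $1\le\dim X-d\le K$.

	If $d\ge D$, then $w(d)/w(\dim X)\ge e^{-c_1(d+K)/2}$. If $d<D$, this ratio is at least $\exp(n^{5/4}-\beta K(D+K))$. By Propositions~\ref{prop:narrow} and~\ref{prop:ordinary}, the flats reached from $X$ by one step of a given kind therefore have total mass at most $\mu(X)/10$. We sum the geometric series. Starting from $\Hy^m$ and taking at least one step, we find:
	\begin{enumerate}[\upshape(i)]
		\item[(i)] the flats reached by narrow steps alone have total mass at most $\mu(\Hy^m)/9$;
		\item[(ii)] the flats reached by steps of either kind have total mass at most $\mu(\Hy^m)/4$.
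	\end{enumerate}

	First we show that every tame $k$-flat $Y\neq\Hy^m$ of dimension at least $2$ is counted in (ii). Suppose that we have reached a flat $X\supsetneq Y$. There is $g\in\Lambda_Y$ of rank at most $k$ with $X'=X\cap\Fix(g)\ne X$. The flat $X'$ contains $Y$, so it is tame for $\Lambda$. If it is tame for $\Lambda^X$, an ordinary step leads to $X'$. If not, a narrow step leads to a flat containing $X'$. In both cases we reach a smaller flat that contains $Y$, and the process ends at $Y$.

	Next, let $Y$ be a flat of any dimension that is not tame. Let $\cA$ be the set of $Z\in\cZ(\Lambda)$ that vanish on $Y$ and satisfy $\|Z\|\le\delta$. Let $E$ be their common zero set. Then
	\begin{align}
		Y\subset E\ne\Hy^m,\qquad \Lambda_Y\text{ preserves }E. \label{eq:E}
	\end{align}
	We claim that $E$ is counted in (i).

	Suppose that narrow steps have led to a flat $X\supsetneq E$ preserved by $\exp\cA$. The nonzero restrictions to $X$ of elements of $\cA$ belong to $\cZ(\Lambda^X)$ and have norm at most $\delta$. There is at least one, because $X\ne E$. Choose $Z_0\in\cZ(\Lambda^X)$ of least norm among the elements vanishing on $E$. Its zero set $X'$ is narrow for $\Lambda^X$ and contains $E$. By Proposition~\ref{prop:zass}, $Z_0$ commutes with the restrictions of the elements of $\cA$. So $\exp\cA$ preserves $X'$. We can repeat this until we arrive at $E$, which proves the claim.

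	We conclude by induction on $m$, the case $m=2$ being empty. Let $Y$ be a $k$-flat of dimension at least $2$ that is not tame. By \eqref{eq:E}, it is a $k$-flat for the lattice $\Lambda^E$, possibly equal to $E$. By induction, the flats $Y$ attached to a given $E$ have total mass at most $2\mu(E)$. Adding the tame flats, we obtain a total mass of at most $(\frac14+\frac29)\mu(\Hy^m)$. Finally, \eqref{eq:main} follows from \eqref{eq:w}.
\end{proof}

Let $F\subset\Gamma$ be a subgroup as in Theorem~\ref{thm:vol}. If $\dim\Fix(F)\ge2$, put $Y=\Fix(F)$. Otherwise, intersect the fixed sets of the generators one after another, and let $Y$ be the last intersection of dimension at least $2$. Then $\dim Y\le k+1$. In both cases $Y$ is a $k$-flat whose dimension $d$ satisfies $2\le d\le n/\log n$. Applying \eqref{eq:AW} to the lattice $\Gamma^Y$ gives $v(Y)\ge\exp(-Cn^2/\log n)$. By \eqref{eq:main},
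\begin{align*}
	\vol(\Gamma\bs\Hy^n) &\ge \exp\bigl(cn(n-d)-Cn^2/\log n\bigr).
\end{align*}
For large $n$ this proves Theorem~\ref{thm:vol}, after decreasing $c$.

\section{Proof of Theorem \ref{thm:top}}
\label{sec:proof-2}

The Euler characteristic also involves the flats of dimension zero, to which Proposition~\ref{prop:thick} does not apply. We call a point $p$ \emph{good} if $\Fix(\Lambda_p)=\{p\}$ and, for every subspace $S$ containing $p$, the group $\Lambda_S$ is generated by elements of rank at most $k$.

\begin{prop}
	\label{prop:points}
	The good points have total mass at most $\mu(\Hy^m)$.
\end{prop}
\begin{proof}
	Let $p$ be a good point that is tame. We first show that
	\begin{align}
		|\Lambda_p| &\le \exp(Cn\log n). \label{eq:order}
	\end{align}
	By Proposition~\ref{prop:count}(1), applied to the finite group $\Lambda_p$, this group has at most $n^C$ elements of rank at most $k$, all of order at most $L$. Choose at most $m$ of these elements $g$ such that the images of the $g-1$ span $T_p\Hy^m$. An endomorphism of $T_p\Hy^m$ commuting with the chosen elements preserves each of these images. So their commutant has dimension at most $k^2m$. After adding at most $k^2m$ further elements of rank at most $k$, we obtain a set with the same commutant as $\Lambda_p$. An element of $\Lambda_p$ is determined modulo the center by the conjugates of this set. The center thus has index at most $\exp(Cn\log n)$.

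	On a complex irreducible constituent of $T_p\Hy^m$ of dimension $e$, a central element acts by a scalar $\zeta$, and $\zeta^e$ is its determinant. Since $\Lambda_p$ is generated by elements of order at most $L$, we have $\zeta^{e\,L!}=1$. So the center has order at most $(n\,L!)^n$, and \eqref{eq:order} follows.

	Next we attach to $p$ a subspace $S$. If $p$ is $\delta$-thick, we take $S=\{p\}$. Otherwise, the elements $Z\in\cZ(\Lambda)$ with $\|Z\|_p\le\delta$ form a nonempty commuting set that is invariant under $\Lambda_p$. None is parabolic, since $\Lambda_p$ fixes no ideal point. If all were elliptic, their common zero set would be $\Lambda_p$-invariant. It would then contain $p$, contrary to tameness. So one of them is loxodromic, and we let $S$ be its axis. The line $S$ is $\Lambda_p$-invariant. Hence it contains $p$, and $\Lambda_p$ induces on it the reflection in $p$. A discrete group acting on a line has at most two classes of reflection points. It therefore suffices to count the subspaces $S$.

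	In both cases $\dim\Fix(\Lambda_S)\le k$. Indeed, if $S$ is a line, then $\Lambda_S$ has index two in $\Lambda_p$. A generator of $\Lambda_p$ outside $\Lambda_S$ preserves $\Fix(\Lambda_S)$ and fixes only $p$ in it, and we may take this generator of rank at most $k$. Intersecting fixed sets of generators of $\Lambda_S$, we find a $k$-flat $X\supset S$ with $2\le\dim X\le k+1$. We claim that, for each such $X$, the number of $\Lambda^X$-classes of subspaces $S\subset X$ arising in this way is at most
	\begin{align}
		\exp(Cn\log n)\,v(X). \label{eq:S}
	\end{align}
	Note that $|(\Lambda^X)_S|\le|\Lambda_p|$, which is bounded by \eqref{eq:order}. There are three cases.

	Suppose that $S=\{p\}$. The $\varepsilon$-ball about $p$ in $X$ has volume at least $c/|\Lambda_p|$ modulo its stabilizer. Any other point $p'$ of this kind within $2\varepsilon$ of $p$ is cut out in $X$ by the fixed sets of at most $k+1$ elements of rank at most $k$. These elements move $p$ by at most $4\varepsilon$. By Proposition~\ref{prop:count}(1), at most $n^C$ of the balls pass through a given point. This gives \eqref{eq:S} for points.

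	Now let $S$ be a line. A power of the loxodromic element preserves $X$, because only finitely many flats contain $S$. Let $l$ be the smallest positive translation length along $S$ in $\Lambda^X$. Let $l_0>0$ be a small constant depending only on $k$.

	Suppose that $l\ge l_0$. By \eqref{eq:lip} and Proposition~\ref{prop:zass}, distinct lines $S$ have disjoint $1$-neighbourhoods. The $1$-neighbourhood of $S$ in $X$ has volume at least $cl_0/|\Lambda_p|$ modulo its stabilizer. This gives \eqref{eq:S} for these lines.

	Suppose finally that $l<l_0$. Put $m'=\dim X$, $a=\lfloor(m'-1)/2\rfloor$ and $u=l^{1/(a+1)}$. Let $\gamma\in\Lambda^X$ translate $S$ by $l$. The rotational part of $\gamma^2$ has $a$ angles. By Dirichlet's theorem, there is $1\le i\le\lceil1/u\rceil^a$ such that all angles of $\gamma^{2i}$ are at most $Cu$. Its translation length is also at most $Cu$. So $\gamma^{2i}=\exp Z$ with $Z$ loxodromic, of norm at most $Cu$ along $S$, and of rank at most $k+2\le K$. Apply \eqref{eq:lip} and Proposition~\ref{prop:zass} to $\Lambda^X$. They show that the tubes of radius $\log(\delta/(Cu))$ about these lines in $X$ are pairwise disjoint. The radius is at least $1$ if $l_0$ is small. Modulo its stabilizer, each tube has volume at least
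	\begin{align*}
		c\,l\,u^{-(m'-1)}/|\Lambda_p| &\ge c/|\Lambda_p|,
	\end{align*}
	since $m'-1\ge a+1$. This completes the proof of \eqref{eq:S}.

	We have $w(0)\ge\exp(n^{5/4})\,w(\dim X)$. By \eqref{eq:S}, the tame good points attached to $X$ thus have mass at most $\mu(X)/10$. By Proposition~\ref{prop:main}, the tame good points have total mass at most $\mu(\Hy^m)/5$.

	For the other good points we argue by induction on $m$. To such a point $p$ we attach the flat $E$ of \eqref{eq:E}, with $Y=\{p\}$. We check that the points attached to $E$ have mass at most $\mu(E)$.
	\begin{itemize}
		\item If $\dim E\ge2$, then $p$ is good for $\Lambda^E$, because $\Lambda_p$ preserves $E$. The induction hypothesis applies.
		\item If $\dim E=1$, then $p$ is a reflection point of $\Lambda^E$. There are at most two classes of these, and $2/w(0)\le1/w(1)$.
		\item If $\dim E=0$, then $E=\{p\}$.
	\end{itemize}
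	By (i) in \S\ref{sec:proof-1}, the good points that are not tame have total mass at most $\mu(\Hy^m)/9$. This proves the proposition.
\end{proof}

Let $\Gamma$ be as in Theorem~\ref{thm:top}. The pointwise stabilizer of a subspace is the stabilizer of a generic point in it. So every flat is a $k$-flat, and every flat of dimension zero is a good point. Propositions~\ref{prop:main} and~\ref{prop:points}, with \eqref{eq:w}, give
\begin{align}
	\sum v(Y) &\le e^{-cn}\vol(\Gamma\bs\Hy^n). \label{eq:even}
\end{align}
Here and below, the sum is over the classes of even-dimensional flats $Y\ne\Hy^n$.

For a flat of even dimension $d$, the Gauss--Bonnet formula reads
\begin{align*}
	|\chi(\Gamma^Y)| &= 2v(Y)/\vol(\Sph^d).
\end{align*}
This includes the case $d=0$. For large $n$ we have $\vol(\Sph^d)\ge\vol(\Sph^n)$ for all $d\le n$. Hence \eqref{eq:even} implies
\begin{align}
	\sum|\chi(\Gamma^Y)| &\le e^{-cn}\,|\chi(\Gamma)|. \label{eq:chi}
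\end{align}

By Brown's formula \cite{Bro}, $\chi_{\rm top}(\Gamma)$ is the sum of the orbifold Euler characteristics of the centralizers of the elements of finite order, taken over conjugacy classes. We group these elements according to their fixed sets. Flats of odd dimension contribute zero, since their quotients are compact. We obtain
\begin{align}
	\chi_{\rm top}(\Gamma)-\chi(\Gamma) &= \sum\frac{|\{g\in\Gamma_Y:\Fix(g)=Y\}|}{|\Gamma_Y|}\,\chi(\Gamma^Y). \label{eq:brown}
\end{align}
Together with \eqref{eq:chi}, this is the second inequality of the theorem.

Since $n$ is even, a nontrivial orientation-preserving element of finite order fixes a proper flat of even dimension. Let $Y$ be an even-dimensional flat of least dimension. If $Y$ is a point, then $\chi(\Gamma^Y)=1$. Otherwise $\Gamma^Y$ has no proper flat of even dimension. Then \eqref{eq:brown}, applied to $\Gamma^Y$, shows that $\chi(\Gamma^Y)=\chi_{\rm top}(\Gamma^Y)$ is an integer. It is nonzero by the Gauss--Bonnet formula. In both cases the left side of \eqref{eq:chi} is at least $1$, so $|\chi(\Gamma)|\ge e^{cn}$.

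It remains to treat the sphere. Suppose that $\Gamma$ is discrete and that $\Gamma\bs\Hy^n$ is a closed topological manifold. We use a theorem of Lange \cite{Lan}. If $G\subset\Or(n)$ is finite and $\R^n/G$ is a topological manifold, then $G$ is the product of a group generated by rotations and of copies of the binary icosahedral group. Each copy acts on a subspace of dimension $4$ and trivially on its orthogonal complement. So all point stabilizers in $\Gamma$ are generated by orientation-preserving elements of rank at most $4$.

If $\Gamma$ has torsion, the two inequalities with $k=4$ give $|\chi_{\rm top}(\Gamma)|\ge e^{cn}-1>2$ for large even $n$. If $\Gamma$ is torsion-free, the quotient is aspherical. In neither case is it a sphere, and Theorem~\ref{thm:top} is proved.

\section{Remarks on the hypotheses and the constants}
\label{sec:rmks}

Theorem~\ref{thm:vol} does not settle the growth conjecture for all lattices. The chain of subspaces along which we gain volume comes from the torsion, so nothing is obtained for a manifold without symmetries. The theorem does apply to manifolds with a suitable finite group of isometries. For instance, the closed hyperbolic manifolds with hyperoctahedral symmetry that Charney and Davis use for strict hyperbolization \cite{CD} must have volume at least $e^{cn^2}$.

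The bound $n/\log n$ in Theorem~\ref{thm:vol} is needed only to compensate for \eqref{eq:AW} on the last flat. Inequality \eqref{eq:main} holds in every codimension. Any improvement of \eqref{eq:AW} would therefore weaken the hypothesis of the theorem.

Each of our steps gains a factor $e^{cn}$. For the unit groups of $-x_0^2+x_1^2+\dots+x_n^2$, passing from dimension $n-1$ to dimension $n$ gains about $n^{n/2}$. This accounts for the missing factor $\log n$ in the exponent, and we do not know how to recover it without arithmetic input. We have not computed $c$ or $n_0$. The proof makes $n_0$ very large, so it says nothing about the minimal volume in dimension five considered in \cite{EK}. Finally, the proof of Theorem~\ref{thm:top} rests on the Euler characteristic. It leaves open whether spheres of large odd dimension can be quotients of hyperbolic space.

\end{document}
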